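\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}

\title{Multicolor Erd\H{o}s--Hajnal patterns with polynomial bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Hajnal proved that if a $q$-coloring of the edges of $K_N$ avoids a fixed colored graph $F$, then some color is missing from a set of $\exp(\Omega(\sqrt{\log N}))$ vertices. They conjectured in 1989 that the set can be taken to have polynomial size. This is easy when $F$ can be taken apart by monochromatic cuts. We prove that among the colored graphs $F$ which omit one of the $q$ colors, there are no other cases. In particular, the multicolor Erd\H{o}s--Hajnal conjecture is false for every $q\geq 3$. If $F$ is chordal, for example complete, then our construction has no such set larger than $\exp(O(\sqrt{\log N\log\log N}))$, so the original bound is nearly tight. By passing to shadows, we also determine exactly when the Ramsey numbers of hedgehogs are polynomial, settling a problem of Conlon, Fox and R\"odl.
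\end{abstract}

\section{Introduction}\label{sec:intro}

The Erd\H{o}s--Hajnal conjecture is a central problem of Ramsey theory. A {\em pattern} is a graph $F$, not necessarily complete, whose edges are colored with colors from $[q]$. A {\em copy} of $F$ in an edge-colored complete graph is an injection of $V(F)$ which preserves the color of every edge of $F$. Let $R_q(F,t)$ be the least $N$ such that every $q$-coloring of the edges of $K_N$ contains a copy of $F$ or a set of $t$ vertices on which one of the $q$ colors is missing. Erd\H{o}s and Hajnal \cite{EH} proved that for all fixed $q$ and $F$,
\begin{equation}\label{eq:EH}
R_q(F,t)\leq \exp\big(O(\log^2 t)\big),
\end{equation}
and conjectured that $R_q(F,t)$ is always bounded by a polynomial in $t$.

The best known case is $q=2$, which is the question about graphs with a forbidden induced subgraph. In this case Buci\'c, Nguyen, Scott and Seymour \cite{BNSS} improved the exponent in \eqref{eq:EH} to $O(\log^2t/\log\log t)$. For $q=3$, Fox, Grinshpun and Pach \cite{FGP} proved the conjecture when $F$ is the rainbow triangle. Their proof relies on Gallai's structure theorem, which is lost once the host has a fourth color. Conlon, Fox and R\"odl \cite{CFR} singled out this four-color case, and patterns which omit a color of the host were studied further by Axenovich, Riasanovsky and Weber \cite{ARW}. The lower bounds in these papers are all polynomial.

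There is one simple reason for $R_q(F,t)$ to be polynomial. A {\em monochromatic cut} of a pattern is a partition of its vertices into two non-empty sets such that all edges between them, if there are any, have the same color. Call $F$ {\em separable} if each of its induced subgraphs on at least two vertices has a monochromatic cut. The substitution argument of Alon, Pach and Solymosi \cite{APS} gives a polynomial bound for every separable pattern (see Claim \ref{claim:separable}). Our main result is that as soon as the host has a spare color, there is no other reason.

\begin{theorem}\label{theo:main}
Let $F$ be a pattern which omits at least one of the $q$ colors. Then $R_q(F,t)$ is polynomial in $t$ if and only if $F$ is separable.
\end{theorem}

For chordal patterns, and in particular for the complete patterns considered in \cite{EH}, there is almost nothing between a polynomial and the bound \eqref{eq:EH}.

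\begin{theorem}\label{theo:chordal}
Let $F$ be a chordal pattern which omits at least one of the $q$ colors and is not separable. Then $R_q(F,t)\geq \exp\big(\Omega(\log^2t/\log\log t)\big)$.
\end{theorem}

Theorem \ref{theo:chordal} applies, for every $q\geq3$, to the coloring of $K_4$ by a red path and a blue path of three edges each. It also applies to the rainbow triangle for every $q\geq 4$. So the conjecture fails\footnote{If one insists that $F$ use all $q$ colors, it suffices to add vertices to these examples, since enlarging $F$ cannot decrease $R_q(F,t)$.} for every $q\geq 3$, and with three colors one cannot improve on the bound which \cite{BNSS} gives for two. We are not aware of any earlier super-polynomial lower bound on $R_q(F,t)$. We stress that our results say nothing about $q=2$, where a pattern omitting a color is trivially separable.

Moving to hypergraphs, let $k>\ell\geq2$. The {\em hedgehog} $H_t^{k,\ell}$ is the $k$-uniform hypergraph ($k$-graph for short) obtained from a set of $t$ vertices, called the {\em body}, by extending each $\ell$-subset of the body to an edge using $k-\ell$ new vertices of its own. Let $r(H;q)$ denote the $q$-color Ramsey number of $H$. Conlon, Fox and R\"odl \cite{CFR} proved that $r(H_t^{3,2};q)$ is polynomial for $q=2$ and exponential for $q=4$. They left open whether it is polynomial for $q=3$, and showed that this is equivalent to the four-color problem on rainbow triangles mentioned above. Hedgehogs of higher uniformity were later used by Dubroff, Gir\~ao, Hurley and Yap \cite{DGHY}. We answer the question for all values of the parameters.

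\begin{theorem}\label{theo:hedgehog}
Fix $k>\ell\geq 2$ and $q\geq2$. Then $r(H_t^{k,\ell};q)$ is polynomial in $t$ if and only if $q(\ell-1)<k$. Moreover, if $k^2/4<q\leq\binom k2$, and in particular if $k=q=3$, then
$$
\exp\big(\Omega(\log^2t/\log\log t)\big)\leq r(H_t^{k,2};q)\leq \exp\big(O(\log^2 t)\big).
$$
\end{theorem}

The closest result of this kind that we know of concerns off-diagonal Ramsey numbers of $3$-graphs. Gishboliner, Hajebi and Li \cite{GHL} recently proved a conjecture from \cite{CFG}, stating that these numbers are polynomial only for subgraphs of iterated blowups of an edge. Quasi-polynomial lower bounds for that problem appear in \cite{CFG,CHNP}. We do not use these results.

Our separate treatment of chordal patterns comes from the work of Gishboliner and Shapira \cite{GS}, who characterized the $k$-graphs with a polynomial removal lemma. They decide the question on the $2$-shadow of the $k$-graph, which is either chordal or has a long induced cycle. They use a separate construction in each case, and extend it from the shadow to the $k$-graph. We split into the same two cases, and we too obtain the hypergraph result by extending a construction on the shadow. Chordality plays a different role here: it lets us find a monochromatic cut knowing only how triangles are colored. The constructions are also different, as those of \cite{GS} come from sets with no solutions to linear equations.

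In a {\em partial} $q$-coloring, some sets may remain uncolored. We call a partial $q$-coloring of the $\ell$-subsets of $V$ {\em $t$-rich} if every $t$ elements of $V$ contain an $\ell$-set of each of the $q$ colors. For two or more distinct strings, let $\delta(\cdot)$ be the first position in which they are not all equal. Our first lemma controls triangles.

\begin{lemma}\label{lemma1}
For every $q\geq2$ and large enough $t$, there are $n=\Omega(\log^2t/\log\log t)$ and a $t$-rich partial $q$-coloring of the pairs of $\{0,1\}^n$ with the following property. If $xy,xz,yz$ are all colored and $\delta(y,z)>\delta(x,y)$, then $xy$ and $xz$ have the same color.
\end{lemma}

This gives no information about long induced cycles. Our second lemma controls all configurations of bounded size, at the price of a weaker bound. Say that a set $e$ of $\ell$ distinct strings has {\em type} $c\in[q]$ if $\delta(e)\equiv c \pmod q$ and the $\ell$ strings have pairwise different symbols in position $\delta(e)$.

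\begin{lemma}\label{lemma2}
For all $q,\ell,h\geq2$ and large enough $t$, there are a set $V$ with $|V|\geq\exp((\log t)^{1+1/h})$ and a $t$-rich partial $q$-coloring of its $\ell$-subsets with the following property. For any $h$ colored sets $e_1,\dots,e_h$, there is an injection $x$ from $V$ to a set of infinite strings such that for every $i$, the type of $x(e_i)$ is the color of $e_i$.
\end{lemma}

We prove the two lemmas in Section \ref{sec:proofs} and Theorem \ref{theo:hedgehog} in Section \ref{sec:hedgehog}. First we show how the lemmas give the results on patterns.

\begin{proof}[Proof of Theorems \ref{theo:main} and \ref{theo:chordal}]
Separable patterns are handled by Claim \ref{claim:separable}. Suppose that $F$ is not separable and omits color $q$. Passing to an induced subgraph, which preserves chordality, we may assume that $F$ has at least two vertices and no monochromatic cut. If $F$ is chordal, take the partial coloring of Lemma \ref{lemma1}. Otherwise, take that of Lemma \ref{lemma2} with $\ell=2$ and $h=|E(F)|$. Now give color $q$ to all uncolored pairs. Every $t$ vertices span all $q$ colors, so it is enough to show that there is no copy of $F$. Suppose there is one, and identify it with $F$. Since $F$ omits color $q$, all of its edges were already colored in the partial coloring. We will find a monochromatic cut of $F$, which is a contradiction.

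Assume first that $F$ is chordal. Split $V(F)$ into two non-empty sets $X,Y$ according to the bit in position $\delta(V(F))$. If no edge of $F$ joins $X$ to $Y$ then we are done. Otherwise, fix a color which appears between $X$ and $Y$, and let $Z$ be the set of edges of this color between $X$ and $Y$. A triangle of $F$ which meets both $X$ and $Y$ has exactly two edges between them, and by Lemma \ref{lemma1} these have the same color. Hence every triangle of $F$ has an even number of edges in $Z$. A longer cycle has a chord, so it is the symmetric difference of two shorter cycles. By induction, every cycle of $F$ has an even number of edges in $Z$. Now fix a root in each component of $F$, and classify the vertices by the parity of the number of edges of $Z$ on a path from the root. The edges between the two classes are exactly those of $Z\neq\emptyset$, so this is a monochromatic cut.

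Assume now that $F$ is not chordal. Let $x$ be the injection given by Lemma \ref{lemma2} for the edges of $F$, and put $j=\delta(x(V(F)))$. Choose a symbol which occurs in position $j$ of a string in $x(V(F))$, and separate the vertices having this symbol from the rest. The color of every edge across this cut is congruent to $j$ modulo $q$, so the cut is monochromatic.
\end{proof}

\section{Proofs of Lemmas \ref{lemma1} and \ref{lemma2}}\label{sec:proofs}

Logarithms are natural unless a base is indicated, and implied constants may depend on all parameters other than $t$. We begin with the easy direction of Theorem \ref{theo:main}, following \cite{APS}.

\begin{claim}\label{claim:separable}
If $F$ is separable then $R_q(F,t)$ is polynomial in $t$.
\end{claim}

\begin{proof}
We use induction on $f=|V(F)|$, the case $f=1$ being trivial. Take a monochromatic cut of $F$, give all pairs across it the color of the cut (any color, if the cut has no edges), and continue inside each side. This extends $F$ to a complete separable pattern, so we may assume that $F$ is this pattern. At some point the process splits a set $\{u,v\}$ of size two. Every other vertex is then joined to $u$ and to $v$ in the same color.

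Put $M=R_q(F-v,t)$ and $N=tM^{f-1}$, and consider a $q$-coloring of $K_N$ in which every $t$ vertices span all colors. Every $M$ vertices contain a copy of $F-v$, so the number of such copies is at least
$$
\binom{N}{f-1}\Big/\binom{M}{f-1}\geq (N/M)^{f-1}=tN^{f-2}.
$$
Hence $t$ of these copies agree on all vertices other than $u$. The $t$ images of $u$ span a pair with the color of $uv$, which completes a copy of $F$. So $R_q(F,t)\leq tM^{f-1}$.
\end{proof}

We now describe the construction for Lemma \ref{lemma1}. As in the stepping-up lemma \cite{EHR}, the color of a pair $u,v$ is decided at level $\delta(u,v)$. At each level, the vertices are mapped at random into a fixed colored expander, in the spirit of Alon and R\"odl \cite{AR}. A pair is left uncolored if, at an earlier level, some third vertex could be joined to $u$ and $v$ in different colors. The expander is sparse and has no short cycles, and we will see that this rule therefore cannot erase all pairs of a large set.

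Given an edge-colored graph $G$, say that two of its vertices {\em conflict} if they are joined to a common neighbor by edges of different colors. Note that no vertex conflicts with itself.

\begin{lemma}\label{lem:labels}
Let $q\geq2$, let $M$ be large enough, and put $\rho=M^{-1/20}$. There is a graph $G$ on $[M]$ with edges colored by $[q]$ such that the following hold.
\begin{enumerate}
\item For every color $c$ and every $\Lambda\subseteq[M]$ with $|\Lambda|\geq\rho M$, fewer than $\rho M$ vertices have no edge of color $c$ to $\Lambda$.
\item Every vertex conflicts with at most $\rho^2M$ vertices.
\item There are no $q+1$ pairwise conflicting vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Make each pair an edge independently with probability $M^{-0.9}$, and color the edges uniformly at random. The expected number of cycles of length at most $6$ is at most $4M^{0.6}$. So with high probability there are at most $M^{0.7}$ of them, and by the Chernoff bound all degrees are at most $2M^{0.1}$. Put $m=\lceil\rho M\rceil$. For any two $m$-sets, not necessarily disjoint, at least $\binom m2$ pairs have one end in each. The expected number of edges of a given color among these pairs is at least $M/(3q)$, so there are fewer than $M/(6q)$ with probability at most $e^{-M/(24q)}$. There are only $qM^{2m}=e^{o(M)}$ choices for the color and the two sets, so with high probability this never happens. Fix an outcome with all these properties, and delete an edge from each cycle of length at most $6$ to obtain $G$.

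Any two $m$-sets are still joined by an edge of each color, which gives Item 1. Item 2 holds since $4M^{0.2}\leq\rho^2M$. For Item 3, note that two conflicting vertices have a unique common neighbor. If three vertices conflict pairwise, then the three paths of length two between them have at most six edges in total, and so form a tree. Three vertices of a tree at pairwise distance two have a common neighbor. It follows that in a set of pairwise conflicting vertices, the common neighbor of the first two is adjacent to all of them. By uniqueness, it is joined to them in pairwise different colors, so the set has size at most $q$.\end{proof}

In the next proof, the treatment of the graphs $A_i$ is a form of the Kleitman--Winston argument \cite{KW}. We also use the standard fact that for $m\geq 2$, every $m$-coloring of the edges of a complete graph on $m^{mq}$ vertices contains a monochromatic $K_{q+1}$.

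\begin{proof}[Proof of Lemma \ref{lemma1}]
Decreasing $t$ slightly, we may assume that $t=M^2$ for a large integer $M$. Let $G$ and $\rho$ be as in Lemma \ref{lem:labels}, and put
$$
D=\left\lfloor\frac{\log M}{200q\log\log M}\right\rfloor,\qquad n=\left\lfloor \frac{D\log_2M}{100}\right\rfloor .
$$
Then $n=\Omega(\log^2t/\log\log t)$ and $D\leq n\leq\log^2M$. For each $v\in\{0,1\}^n$ and $i\in[n]$, choose a {\em label} $\lambda_i(v)\in[M]$ uniformly and independently. Say that $u,v$ {\em conflict at level $i$} if $\lambda_i(u),\lambda_i(v)$ conflict in $G$. Call a pair $uv$ {\em clean} if $u,v$ do not conflict at any level smaller than $\delta(u,v)$. If $uv$ is clean, $i=\delta(u,v)$, and $\lambda_i(u)\lambda_i(v)$ is an edge of $G$, then give $uv$ the color of this edge. Leave all other pairs uncolored.

Suppose that $xy,xz$ have different colors and that $\delta(y,z)>\delta(x,y)=:i$. Then also $\delta(x,z)=i$, so $\lambda_i(x)$ is joined to $\lambda_i(y)$ and $\lambda_i(z)$ in different colors. Thus $y,z$ conflict at level $i$, and $yz$ is uncolored. This proves the property concerning triangles. It remains to show that the coloring is $t$-rich with positive probability.

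Fix a color $c$ and a set $S\subseteq\{0,1\}^n$ of size $t$, ordered lexicographically. We expose the labels of $S$ in $n$ rounds, revealing in round $i$ the labels $\lambda_i(v)$ one by one in this order. Let $A_i$ be the graph on $S$ consisting of the clean pairs $uv$ with $\delta(u,v)=i$. This graph is known before round $i$ begins. At any moment of round $i$, let $\Lambda(u)$ be the set of labels $\lambda_i(w)$ of those $A_i$-neighbors $w$ of $u$ which have been exposed so far. Call $u$ {\em full} if $|\Lambda(u)|\geq\rho M$.

Consider the moment just before $\lambda_i(v)$ is exposed, and let $W_i(v)$ be the set of $A_i$-neighbors of $v$ which come after $v$ and are not full. With the sets $\Lambda(\cdot)$ taken at this moment, we {\em mark} the pair $(v,i)$ if one of the following occurs:
\begin{enumerate}
\item[(a)] $v$ conflicts at level $i$ with more than $\rho t$ earlier vertices of $S$;
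\item[(b)] $v$ is full, but $\lambda_i(v)$ has no edge of color $c$ to $\Lambda(v)$;
\item[(c)] $\lambda_i(v)\in\Lambda(u)$ for more than half of the vertices $u\in W_i(v)$.
\end{enumerate}
Condition on all previously exposed labels. By Item 2 of Lemma \ref{lem:labels} and Markov's inequality, (a) has probability at most $\rho$. By Item 1, so does (b). Each $u\in W_i(v)$ has $|\Lambda(u)|<\rho M$, so by Markov's inequality (c) has probability at most $2\rho$. Hence any $m$ given pairs are all marked with probability at most $(4\rho)^m$. Taking $m=\lceil Dt/2\rceil$, we see that the probability of having at least $Dt/2$ marks is at most
$$
\binom{nt}{m}(4\rho)^m\leq(8en\rho)^m\leq\rho^{m/2}\leq M^{-Dt/80}.
$$
There are at most $q2^{nt}\leq qM^{Dt/100}$ choices of $c$ and $S$. So we may fix the labels in such a way that every choice of $c$ and $S$ yields fewer than $Dt/2$ marks.

Suppose for contradiction that $S$ contains no pair of color $c$. Let $S_i$ be the set of $v\in S$ for which $(v,i)$ is unmarked. Call a pair $uv$ {\em exceptional} if there is $i$ such that $u,v\in S_i$ and either $u,v$ conflict at level $i$ or $uv\in A_i$. We claim that
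\begin{equation}\label{eq:exceptional}
\text{there are at most $2n\rho t^2$ exceptional pairs.}
\end{equation}
Fix $i$. By (a), at most $\rho t^2$ pairs in $S_i$ conflict at level $i$. Next, no $u\in S_i$ is full when its label is exposed, since otherwise, by (b), $u$ would form a pair of color $c$ with one of its $A_i$-neighbors. The sets $\Lambda(u)$ only grow during the round, so $u$ is not full at any earlier moment of the round either. Therefore, if $vu$ is an edge of $A_i[S_i]$ with $v$ before $u$, then $u\in W_i(v)$. By (c), exposing the label of a vertex $v\in S_i$ enlarges at least $|W_i(v)|/2$ of the sets $\Lambda(u)$. Each of these $t$ sets is enlarged at most $M$ times in the round. Hence
$$
|E(A_i[S_i])|\leq\sum_{v\in S_i}|W_i(v)|\leq 2Mt\leq\rho t^2,
$$
and summing over $i$ proves \eqref{eq:exceptional}.

At least $t/2$ vertices of $S$ are marked at no more than $D$ levels. By the pigeonhole principle, there are $J\subseteq[n]$ with $|J|=D$ and $T\subseteq S$ with $|T|\geq t/(2n^D)$ such that $T\subseteq S_i$ for every $i\notin J$. Let $uv$ be a non-exceptional pair in $T$. If $i=\delta(u,v)$ is not in $J$, then $uv\notin A_i$, so $uv$ is not clean. Thus $u,v$ conflict at some level, and this level must be in $J$ since $uv$ is not exceptional. The non-exceptional pairs in $T$ are therefore covered by the $2D$ graphs
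$$
\{uv:\delta(u,v)=j\}\quad\text{and}\quad\{uv: u,v\text{ conflict at level }j\},\qquad j\in J.
$$
None of these graphs contains $K_{q+1}$: those of the first kind are bipartite, and for the second kind this is Item 3 of Lemma \ref{lem:labels}. So every $Q:=(2D)^{2Dq}$ vertices of $T$ contain an exceptional pair. Since $|T|\geq M\geq Q$, the number of exceptional pairs is at least $\binom{|T|}{2}/\binom Q2\geq(|T|/Q)^2$. Comparing with \eqref{eq:exceptional}, and using $n\leq\log^2M$ and $2D\leq\log M$, we get
$$
M^{0.05}=1/\rho\leq 8n^{2D+1}Q^2\leq 8(\log M)^{4(q+1)D+2}\leq 8M^{0.03}\log^2M .
$$
This is false for large $M$, which completes the proof.
\end{proof}

For Lemma \ref{lemma2}, we give each vertex many random strings, and color a set only if it has the same type in an entire group of them. Any $h$ groups will have a member in common, which gives the required injection. On the other hand, each string will belong to only a small fraction of the groups, so it is very unlikely that all groups fail on a given $t$-set. To make this precise we use Finner's inequality \cite{Finner} in the following form.

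\begin{lemma}[\cite{Finner}]\label{lem:finner}
Let $(X_z)_{z\in \mathcal Z}$ be independent random variables. For $a\in[p]$, let $E_a$ be an event determined by $(X_z)_{z\in I_a}$, where $I_a\subseteq\mathcal Z$. If each $z$ lies in at most $h$ of the sets $I_a$, then $\mathbb P[E_1\cap\dots\cap E_p]\leq\prod_{a=1}^p\mathbb P[E_a]^{1/h}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lemma2}]
For a large integer $p$, put
$$
K=\binom{p-1}{h-1},\qquad \kappa=K\ell^2,\qquad b=\kappa^2,\qquad t_p=b^{4qK},\qquad N=\big\lfloor b^{Kp/(16h)}\big\rfloor .
$$
Choose the largest $p$ with $t_p\leq t$. Then $\log t=\Theta(p^{h-1}\log p)$ and $\log N=\Theta(p^h\log p)$, so $\log N\geq(\log t)^{1+1/h}$ for large $t$. A $t_p$-rich coloring is also $t$-rich, so from now on we write $t$ for $t_p$.

Let $V$ be a set of size $N$. For each $v\in V$ and each $h$-subset $z$ of $[p]$, choose a string $x_z(v)\in[b]^{\mathbb N}$ uniformly and independently. Almost surely, every map $x_z$ is injective. For $a\in[p]$, call an $\ell$-set $e\subseteq V$ {\em $(a,c)$-good} if $x_z(e)$ has type $c$ for all $K$ sets $z$ containing $a$. Give $e$ color $c$ if it is $(a,c)$-good for some $a$. Any two elements of $[p]$ lie in a common $z$, so no set receives two colors. Similarly, if $e_i$ is $(a_i,c_i)$-good for $i=1,\dots,h$, then any $z\supseteq\{a_1,\dots,a_h\}$ gives the required injection $x=x_z$. It remains to prove that the coloring is $t$-rich with positive probability.

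Fix a color $c$, a $t$-set $S\subseteq V$ and $a\in[p]$. Let $E_a$ be the event that $S$ has no $(a,c)$-good subset. We view each $v\in S$ as the random point $(x_z(v))_{z\ni a}$ of $([b]^{\mathbb N})^K$. A {\em box} is a subset of this space obtained by prescribing a prefix of each of the $K$ strings, and its {\em length} is the total number of prescribed symbols. A box of length $m$ has measure $b^{-m}$, and there are at most $(Kb)^m$ such boxes. Put $m=(c-1)K+qK\leq2qK$.

We claim that if $E_a$ holds, then for every non-empty $U\subseteq S$, some box of length $m$ contains at least $\kappa^Kb^{-m}|U|$ points of $U$. First prescribe the first $c-1$ symbols of all the strings, keeping at least a $b^{-(c-1)K}$ fraction of $U$. We now perform $K$ steps, maintaining that every prefix has length congruent to $c-1$ modulo $q$. At each step there is a string in which at least a $1/\kappa$ fraction of the remaining points have the same next symbol. Indeed, otherwise $\ell$ independently chosen remaining points would have pairwise different next symbols in all $K$ strings with probability at least $1-K\binom\ell2/\kappa>0$, and such points form an $(a,c)$-good set. Prescribe this symbol, and then the most popular choice for the following $q-1$ symbols of the same string. The step adds $q$ to the length, and keeps at least a $\kappa^{-1}b^{-(q-1)}=\kappa b^{-q}$ fraction of the points. After $K$ steps we have the claimed box.

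Apply the claim repeatedly to the set of points of $S$ not yet covered. We find that if $E_a$ holds, then some $B:=b^m\kappa^{-K}$ boxes of length $m$ together cover at least $t/2$ points of $S$. The union of $B$ such boxes has measure at most $\kappa^{-K}$. The number of ways to choose them is at most $(Kb)^{mB}\leq2^t$, because $mB\log_2(Kb)\leq b^{2m}\leq t$. As the points of $S$ are independent,
$$
\mathbb P[E_a]\leq 2^t\cdot2^t\cdot\kappa^{-Kt/2}=4^tb^{-Kt/4}\leq b^{-Kt/8}.
$$
Each map $x_z$ affects exactly $h$ of the events $E_1,\dots,E_p$. By Lemma \ref{lem:finner}, the probability that $S$ contains no set of color $c$ is at most $b^{-Ktp/(8h)}$. Finally, $qN^tb^{-Ktp/(8h)}<1$, so the union bound over $c$ and $S$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{theo:hedgehog}}\label{sec:hedgehog}

The next two claims translate between colorings of $k$-sets and colorings of their $\ell$-shadow, that is, of the $\ell$-sets. Both adapt the arguments given in \cite{CFR} for $k=3$ and $\ell=2$.

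\begin{claim}\label{claim:lift}
Suppose that the $\ell$-subsets of $V$ have a $t$-rich partial $q$-coloring in which no $k$-set contains all $q$ colors. Then $r(H_t^{k,\ell};q)>|V|$.
\end{claim}

\begin{proof}
Give each $k$-set a color which does not appear on its $\ell$-subsets. For every $c$, the body of any copy of $H_t^{k,\ell}$ contains an $\ell$-set of color $c$. The edge extending this set does not have color $c$, so the copy is not monochromatic.
\end{proof}

\begin{claim}\label{claim:shadow}
Let $u\geq k$ and $N>qkt^\ell u^{\ell+1}$. Suppose that the $k$-subsets of $[N]$ have a $q$-coloring with no monochromatic $H_t^{k,\ell}$. Then there are $\ell$-graphs $G_1,\dots,G_q$, not necessarily edge-disjoint, on a common set $U$ of size $u$, such that the following hold.
\begin{enumerate}
\item Every $t$-subset of $U$ contains an edge of each $G_c$.
\item No $k$-subset of $U$ contains an edge of each $G_c$.
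\end{enumerate}
\end{claim}

\begin{proof}
The hedgehog has at most $kt^\ell$ vertices. Call an $\ell$-set $A$ {\em $c$-poor} if there is a set $T(A,c)$ of at most $kt^\ell$ vertices, disjoint from $A$, which meets every $k$-set of color $c$ containing $A$. Every $t$-set contains a $c$-poor set. Indeed, otherwise we could extend its $\ell$-subsets one at a time to edges of color $c$, each time avoiding all other vertices used so far, and obtain a monochromatic hedgehog.

There are at most $qkt^\ell N^\ell$ sets of the form $A\cup\{w\}$, where $A$ is $c$-poor for some $c$ and $w\in T(A,c)$. A random $u$-subset of $[N]$ contains any one of them with probability at most $(u/N)^{\ell+1}$. So some $u$-set $U$ contains none of them. Let $G_c$ consist of the $c$-poor subsets of $U$. Item 1 was proved above. A $k$-subset of $U$ containing an edge $A$ of $G_c$ avoids $T(A,c)$, and so does not have color $c$. Since every $k$-set has some color, Item 2 follows.
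\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:hedgehog}]
Suppose first that $q(\ell-1)<k$, and let $t\geq k$. We show that the conclusion of Claim \ref{claim:shadow} is impossible for $u=qt$, which gives $r(H_t^{k,\ell};q)=O(t^{2\ell+1})$. By Item 1, each $G_c$ has fewer than $t$ isolated vertices. So some vertex lies in an edge of each of $G_1,\dots,G_q$. These $q$ edges cover at most $1+q(\ell-1)\leq k$ vertices, contradicting Item 2.

Suppose next that $q(\ell-1)\geq k$, and take the coloring of Lemma \ref{lemma2} with $h=q$. By Claim \ref{claim:lift}, a super-polynomial lower bound follows once we show that no $k$-set $X$ contains sets $e_1,\dots,e_q$ of colors $1,\dots,q$. Assume that $X$ does, let $x$ be the injection given by the lemma, and let $n_j$ be the number of different prefixes of length $j$ of the strings in $x(X)$. The sequence $n_j$ is non-decreasing, with $n_0=1$ and $n_j\leq k$. At each position $j=\delta(x(e_c))$ it increases by at least $\ell-1$. These $q$ positions are distinct, as they are distinct modulo $q$. Hence $k\geq1+q(\ell-1)$, a contradiction.

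Finally, let $\ell=2$ and $k^2/4<q\leq\binom k2$. In the coloring of Lemma \ref{lemma1} there is no triangle with three different colors, since any three distinct binary strings can be named $x,y,z$ so that $\delta(y,z)>\delta(x,y)$. By Mantel's theorem, any $q$ pairs inside a $k$-set contain a triangle. So no $k$-set contains all $q$ colors, and Claim \ref{claim:lift} gives the lower bound.

For the upper bound, color the edges of $K_k$ with $1,\dots,q$ so that each of these colors appears, and call the resulting pattern $F$. Put $u=R_{q+1}(F,t^2)$, so that $u\leq\exp(O(\log^2t))$ by \eqref{eq:EH}. It is enough to show that the conclusion of Claim \ref{claim:shadow} is impossible for this $u$. For each pair in $U$, choose $c\in[q+1]$ uniformly and independently. Give the pair color $c$ if $c\leq q$ and the pair is an edge of $G_c$, and give it color $q+1$ otherwise. By Item 1 and Tur\'an's theorem, every $t^2$ vertices span at least $t^3/4$ edges of each $G_c$. So a given set of $t^2$ vertices misses a given one of the $q+1$ colors with probability at most $\exp(-t^3/(4q+4))$. As $u^{t^2}=\exp(O(t^2\log^2t))$, for large $t$ there is an outcome in which every $t^2$ vertices span all $q+1$ colors. By the choice of $u$, this coloring contains a copy of $F$, and its $k$ vertices contradict Item 2.
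\end{proof}

\end{document}
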